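\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\def\p{\partial}

\begin{document}

\title[Increasing stability for almost every metric]{Increasing stability in the anisotropic Calder\'on problem at one large frequency, for almost every metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of a Riemannian metric, in dimensions $\ge3$, from the Dirichlet--to--Neumann map of the linear Helmholtz equation at a single large frequency $\lambda$. For almost every metric of class $C^k$, we show that data with error $\lambda^{-2k}$ determine the metric up to an isometry and an error $\mathcal O(\lambda^{-1/3})$, for frequencies outside a set of small measure. Among nearby metrics, this holds as soon as every point lies on one non-tangential geodesic. If in addition the boundary is strictly convex and the trapped set is empty or thin, it holds among all metrics with a priori bounds, on all manifolds. The metrics compared are assumed to agree near the boundary. Neither lens rigidity nor injectivity of the geodesic ray transform is used. Instead, the weak scattering produced by a typical metric reveals which geodesics intersect. An example shows that the local result fails for some smooth metrics.
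\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $M$ be a compact connected smooth manifold of dimension $n\ge3$ with smooth boundary, and let $g$ be a Riemannian metric on $M$. Let $\lambda>0$ be such that
\begin{itemize}
\item[(A)] $\lambda^2$ is not a Dirichlet eigenvalue of $-\Delta_g$.
\end{itemize}
The Dirichlet--to--Neumann map $\Lambda_g^\lambda:H^{1/2}(\p M)\to H^{-1/2}(\p M)$ sends $u|_{\p M}$ to $\p_\nu u|_{\p M}$, where $(-\Delta_g-\lambda^2)u=0$. The anisotropic Calder\'on problem asks for $g$, up to a diffeomorphism fixing the boundary, given this map.

For a long time uniqueness was known only in special geometries, see \cite{LU,DKSU}. Recent preprints announce it at zero frequency for all smooth metrics \cite{OAI}, and for smooth potentials on any given manifold \cite{CJLT}. At zero frequency, however, the stability is at best logarithmic \cite{Man}. The reason to work at a large frequency is the expectation of \emph{increasing stability} \cite{Isa}: data of polynomial accuracy in $\lambda$ should determine the medium up to a negative power of $\lambda$.

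The available high frequency results for linear equations on manifolds pass through geodesic data. Potentials are recovered in \cite{UW,MSS} by inverting the geodesic ray transform on non-trapping manifolds. For metrics, the strongest result we know is due to Ceki\'c, Krupchyk, Sahoo and Uhlmann \cite{CKSU}. On non-trapping manifolds with strictly convex boundary they recover the lens data from $\Lambda_g^\lambda$, with error $\mathcal O(\lambda^{-1/2})$ for metrics agreeing near the boundary, and they expect a H\"older stability statement to hold. To pass from the lens data to the metric one needs lens rigidity. This is known under further assumptions, such as a convex foliation \cite{SUV}, and it can fail in the presence of trapping \cite{CK}.

Krupchyk, Ma, Sahoo, Salo and St-Amant \cite{KMSSS} avoided the ray transform by adding a cubic term $qu^3$ to the equation. Two beams then interact where their geodesics meet. This gives uniqueness for $q$, on a known manifold that may be trapping.

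Here we show that, for a typical metric of finite smoothness, the linear equation already has such an interaction, and that it determines the metric itself in a stable way.

We first say what is meant by typical. Embed $M$ in a closed connected $n$-manifold $N$, with a smooth background metric $\hat g$. Let $(\psi_j)$ be a real orthonormal basis of eigenfunctions, $-\Delta_{\hat g}\psi_j=\mu_j^2\psi_j$. Fix an integer $k\ge300n$ and any $C^k$ metric $g_0$ on $N$, and set
\begin{equation}\label{eq:random}
g=e^{2\sigma}g_0,\qquad \sigma=\sum_jc_jX_j\psi_j,\qquad c_j=(1+\mu_j)^{-k-2n-1}.
\end{equation}
The $X_j$ are independent and uniformly distributed on $[-1,1]$. Since $\|\psi_j\|_{C^m}\le C_m(1+\mu_j)^{m+n}$, Weyl's law shows that $\sigma$ ranges over a bounded subset of $C^k(N)$. A statement holds for \emph{almost every metric} if, for each $g_0$, it holds with probability one. This is prevalence in the sense of \cite{HSY}, within every conformal class. In particular, such metrics are dense in the $C^k$ topology.

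The metrics $g'$ compared with $g$ are not random. Let $M'$ be a compact connected manifold in which a neighborhood of $\p M'$ is identified with a collar $\mathcal C$ of $\p M$. A \emph{comparison family} on $M'$ is a set $\mathcal B$ of metrics that is bounded in $C^k$, uniformly positive definite, and such that $g'=g$ on $\mathcal C$ for all $g'\in\mathcal B$. We extend $g'$ by $g$ to the closed manifold $N'=M'\cup(N\setminus M)$. As in \cite[Theorem 2.1]{KMSSS}, we exclude the frequencies
\[
J_{g'}=\{\lambda\ge1:\dist(\lambda^2,\operatorname{Spec}(-\Delta_{g'}\text{ on }N'))<\lambda^{-n}\}.
\]
There are $\mathcal O(\lambda^n)$ eigenvalues below $\lambda^2$, so that $|J_{g'}\cap[\lambda_0,\infty)|\le C/\lambda_0$, uniformly in $g'\in\mathcal B$.

A geodesic segment is \emph{non-tangential} if it meets $\p M$ exactly at its endpoints, and does so transversally. Our first result uses the following condition:
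\begin{itemize}
\item[(V)] every point of $M$ lies on a non-tangential geodesic.
\end{itemize}
This is an open condition on $g$. For every smooth metric it holds at almost every interior point, see \cite[Lemma 5.1]{KMSSS}.

\begin{thm}\label{thm1}
For almost every metric $g$ satisfying (V), and every comparison family $\mathcal B$ on $M$, there are $\varepsilon,C,\lambda_0>0$ and a set $J\subset[1,\infty)$ of finite measure with the following property. Let $g'\in\mathcal B$ and $\|g'-g\|_{C^0}\le\varepsilon$. Let $\lambda\ge\lambda_0$, $\lambda\notin J\cup J_{g'}$, satisfy (A) for $g$ and $g'$. If
\begin{equation}\label{eq:data}
\|\Lambda_g^\lambda-\Lambda_{g'}^\lambda\|_{H^{1/2}\to H^{-1/2}}\le\lambda^{-2k},
\end{equation}
then there is a diffeomorphism $F$, equal to the identity near $\p M$, such that
\begin{equation}\label{eq:concl}
\|F^*g'-g\|_{C^2(M)}\le C\lambda^{-1/3}.
\end{equation}
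\end{thm}

For our global result, let $\Gamma\subset SM$ be the set of unit vectors whose geodesic remains in $M$ for all positive times or for all negative times. We assume that
\begin{itemize}
\item[(V1)] $\p M$ is strictly convex, and $\Gamma$ has $(2n-2)$-dimensional Hausdorff measure zero.
\end{itemize}

\begin{thm}\label{thm2}
For almost every metric $g$ satisfying (V) and (V1), the conclusion of Theorem \ref{thm1} holds for every comparison family on every manifold $M'$, with $F:M\to M'$, and with no assumption that $g'$ is close to $g$.
\end{thm}

\begin{exmp}
Every non-trapping manifold with strictly convex boundary satisfies (V) and (V1). Thus Theorem \ref{thm2} recovers almost every metric in the setting of \cite{CKSU}, whatever its conjugate points, and no geometric assumption is made on $g'$. The theorem also applies near the metric of a convex tube around a closed geodesic in negative curvature, where $\dim\Gamma=n$. Condition (V) alone holds near any metric $dr^2+g_r$ on a product $[0,L]\times Y$. There the trapped set may have positive measure.
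\end{exmp}

\begin{rem}
Theorem \ref{thm1} gives the estimate
\[
\inf_F\|F^*g'-g\|_{C^2}\le C\lambda^{2k}\|\Lambda_g^\lambda-\Lambda_{g'}^\lambda\|+C\lambda^{-1/3}.
\]
At noise level $\epsilon$, a measurement at one admissible frequency close to $\epsilon^{-1/(2k)}$ therefore has the H\"older error $\mathcal O(\epsilon^{1/(6k)})$. The exponents and the bound on $k$ have not been optimized.
\end{rem}

\begin{rem}
Appendix \ref{app} shows that ``almost every'' cannot be replaced by ``every'' in Theorem \ref{thm1}. The constants depend on $g$, the method requires finite smoothness, and it does not give exact uniqueness at a fixed $\lambda$. We do not know whether (V1) can be removed from Theorem \ref{thm2}. Agreement of the metrics near the boundary is also assumed in the quantitative theorem of \cite{CKSU}.
\end{rem}

The proofs rest on a gap between single and double scattering. We send in a beam along one geodesic and test the response against a beam along another. If the two geodesics are disjoint, then for \emph{every} $C^k$ metric the response comes from double scattering and is $\mathcal O(\lambda^{-1.12k})$. If they intersect, then for a \emph{random} metric single scattering makes it at least $\lambda^{-1.1k}$. Hence geodesics which meet for $g$ must nearly meet for $g'$. A single frequency does not reveal where or when they meet, and the implication goes in one direction only. The second half of the paper shows that this information is nevertheless enough.

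The idea that a heterogeneous medium reveals broken geodesics is due to Kurylev, Lassas and Uhlmann \cite{KLU}, see also \cite{dHHILU}. In those works the broken geodesics and their travel times are taken as data. The redundancy of single scattering data underlies seismic velocity analysis \cite{SdH}, and recovery from one realization of a random medium appears in \cite{LPS}. Smoothing a rough metric at a scale that depends on the frequency is a standard device, see \cite{Smith}.

Section \ref{sec2} treats resolvent bounds and propagation along rays. Section \ref{sec3} proves the gap just described. Section \ref{sec4} contains two generic properties of geodesics. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec5} and \ref{sec6}.

\section{Resolvent estimates and propagation along rays}\label{sec2}

We write $h=\lambda^{-1}$, always small, and $H^m_h$ for the semiclassical Sobolev spaces. Vectors and covectors are identified by the metric, and $\Phi_t$ is the geodesic flow. In this section and in Lemmas \ref{lem:upper} and \ref{lem:lower}, $g$ is any member of a bounded, uniformly positive definite set of $C^k$ metrics on $N$ or $N'$. All constants are uniform over this set.

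\subsection{An absorbing resolvent}
For a large integer $l$, let $M_l$ be the closed $1/l$-neighborhood of $M$ with respect to $\hat g$. Fix a smooth function $w\ge0$ with zero set $M_l$, and put $\omega=M_l^{\rm int}\setminus M$. Write $dV_g=\rho_g\,dV_{\hat g}$, where on $N'$ we use a background metric equal to $\hat g$ on $\mathcal C\cup(N\setminus M)$. Set
\[
Q_g=-\tfrac12h^2\Delta_g-ih^{1/2}w,\qquad A_g=\rho_g(Q_g-\tfrac12),\qquad G_g=A_g^{-1}.
\]
The operator $A_g$ is symmetric for the bilinear pairing $(u,v)=\int uv\,dV_{\hat g}$.

\begin{lem}\label{lem:res}
If $\lambda\notin J_g$, then $A_g$ is invertible and
\begin{equation}\label{eq:res}
\|G_g\|_{L^2\to H^2_h}\le h^{-4n}.
\end{equation}
If $g$ and a comparison metric $g'$ satisfy (A) and \eqref{eq:res}, then
\begin{equation}\label{eq:green}
\|G_g-G_{g'}\|_{L^2(\omega)\to L^2(\omega)}\le Ch^{-8n}\|\Lambda_g^\lambda-\Lambda_{g'}^\lambda\|.
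\end{equation}
\end{lem}

\begin{proof}
Let $(Q_g-\frac12)u=f$. Taking imaginary parts gives $\|h^{1/2}wu\|^2\le C\|f\|\|u\|$. The self-adjoint resolvent bound then gives
\[
\|u\|\le Ch^{-n-2}\big(\|f\|+\|f\|^{1/2}\|u\|^{1/2}\big),
\]
so that $\|u\|\le Ch^{-2n-4}\|f\|$. Since $2n+4<4n$ and $A_g$ has index zero, \eqref{eq:res} follows by elliptic regularity.

Let $f_1,f_2$ be supported in $\omega$, and let $u=G_gf_1$, $u'=G_{g'}f_2$. Green's formula in $N\setminus M$ and the symmetry of the operators give
\[
|((G_g-G_{g'})f_1,f_2)|=\tfrac12h^2\Big|\int_{\p M}\big((\Lambda_g^\lambda-\Lambda_{g'}^\lambda)u\big)u'\,dS\Big|.
\]
The trace theorem now yields \eqref{eq:green}.
\end{proof}

\subsection{Propagation}
Let $g_1$ and $g_2$ be mollifications of $g$ at the scales $\epsilon_1=h^{2/5}$ and $\epsilon_2=h^{0.58}$, using a kernel whose moments of orders $1,\dots,k$ vanish. Then
\[
\|g-g_i\|_{C^m}\le C\epsilon_i^{k-m}\quad(m\le k),\qquad\|g_i\|_{C^m}\le C_m\epsilon_i^{-(m-k)_+}.
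\]
It follows that
\begin{equation}\label{eq:moll}
\|A_g-A_{g_i}\|_{H^2_h\to L^2}\le C\epsilon_i^k.
\end{equation}
If \eqref{eq:res} holds, a Neumann series shows that $G_i:=G_{g_i}$ has norm at most $2h^{-4n}$.

Let $S$ be the class of symbols supported in a fixed compact subset of $T^*N$ and satisfying $|\p^\alpha p|\le C_\alpha h^{-2|\alpha|/5}$. We refer to \cite[Chapters 4 and 14]{Zw} for the calculus. The functions that we construct from $g_1,g_2$ have each $C^m$ norm bounded by a power of $h^{-1}$. For them, a remainder that is $\mathcal O(h^\infty)$ in $L^2$ is so in every $C^m$, by interpolation. We say that $u$ is \emph{concentrated on} $Z\subset T^*N$ if $u=\Op(p)u+\mathcal O(h^\infty)$ for some $p\in S$ supported within distance $Ch^{2/5}$ of $Z$.

For $t\ge0$, the operator $U(t)=e^{-itQ_{g_1}/h}$ is a contraction on $L^2(dV_{g_1})$. Let $U^0(t)$, $t\in\R$, be the unitary group obtained by omitting $w$. The flow $\Phi^1_t$ of $g_1$ differs from $\Phi_t$ by $\mathcal O(h^{2(k-1)/5})$ for bounded times.

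\begin{lem}\label{lem:egorov}
For $p\in S$ and bounded $t\ge0$, we have
\[
U(t)\Op(p)=\Op(p_t)U(t)+\mathcal O(h^\infty),
\]
where $p_t\in S$ is supported in $\Phi^1_t(\supp p)$. The same holds for $U^0(t)$, for $t$ of either sign.
\end{lem}

\begin{proof}
By a partition of unity and the semigroup property, it suffices to consider short times in one chart. The Hamilton field $H_1$ of $|\xi|_{g_1}^2/2$ has $C^m$ norm $\mathcal O(h^{-2(m-1)/5})$ for $m\ge1$. By Gronwall's inequality so does $\Phi^1_t$. Composition with $\Phi^1_t$ therefore preserves $S$.

In the composition formula for $\frac ih[Q_{g_1},\Op(p)]$, the terms of order $m\ge2$ that come from $-\frac12h^2\Delta_{g_1}$ are $\mathcal O(h^{(m-1)/5})$. The first order part of the Laplacian contributes $\mathcal O(h^{3/5})$, and $w$ contributes $\mathcal O(h^{1/10})$. Thus
\[
\tfrac ih[Q_{g_1},\Op(p)]=\Op(H_1p+h^{1/10}\tilde p)+\mathcal O(h^\infty),
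\]
with $\tilde p\in S$ supported in $\supp p$. Solving transport equations successively and summing asymptotically, we find $p_t$ with $p_0=p$ and $\p_t\Op(p_t)+\frac ih[Q_{g_1},\Op(p_t)]=\mathcal O(h^\infty)$. Duhamel's formula completes the proof.
\end{proof}

For $c>0$, a \emph{$c$-ray} is a unit speed geodesic $\gamma:[0,T]\to N$ such that $T\le1/c$, $w(\gamma(T))\ge c$, and $\gamma(0)$ is a point of $\omega$ at distance at least $c$ from $\p\omega$. Constants may depend on $c$ from now on.

\begin{lem}\label{lem:tube}
Assume \eqref{eq:res}, and let $Z=\dot\gamma([0,T])$ be the lift of a $c$-ray. If $f$ is concentrated on $Z$, then so are $G_1f$ and $(A_{g_2}-A_{g_1})f$.
\end{lem}

\begin{proof}
Multiplication by $\rho_{g_1}^{\pm1}$ preserves concentration. By a partition of unity with $\mathcal O(h^{-2/5})$ terms, we may assume that $f$ is concentrated at one point $\dot\gamma(s_0)$. By Lemma \ref{lem:egorov}, $u(s)=U(s)\rho_{g_1}^{-1}f$ is concentrated at $\dot\gamma(s_0+s)$.

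Put $t=T-s_0+h^{2/5}$. For $T-s_0\le s\le t$, the function $u(s)$ is concentrated in $\{w\ge c/2\}$. Hence $\frac d{ds}\|u\|^2\le-ch^{-1/2}\|u\|^2+\mathcal O(h^\infty)$, and so $u(t)=\mathcal O(h^\infty)$. Since
\[
A_{g_1}\,\frac ih\int_0^te^{is/2h}u(s)\,ds=f-e^{it/2h}\rho_{g_1}u(t),
\]
the polynomial bound on $G_1$ gives
\begin{equation}\label{eq:G1}
G_1f=\frac ih\int_0^te^{is/2h}u(s)\,ds+\mathcal O(h^\infty).
\end{equation}
This proves the first claim.

The operator $A_{g_2}-A_{g_1}$ is differential, and each derivative of its coefficients costs at most $h^{-0.58}$. When it is composed with elements of $\Op(S)$, each order of the symbolic expansion gains $h^{1-0.58-0.4}=h^{0.02}$. This proves the second claim.
\end{proof}

\section{Single and double scattering}\label{sec3}

For $a$ in a fixed large compact subset of $T^*N$, let $\Pi_a=\Op(p_a)$. Here $p_a\in S$ equals $1$ within distance $h^{2/5}$ of $a$ and vanishes at distance greater than $3h^{2/5}$. We take the kernel of $\Pi_a$ to be supported, in both variables, within $Ch^{2/5}$ of the base point of $a$. Using a net of mesh $h^{1/2}$, we arrange that only $\mathcal O(h^{-n})$ distinct operators occur. They are independent of $g$ and measurable in $h$. Define
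\[
E_g(a,b)=\Pi_b^{\,t}\,G_g\,\Pi_a,
\]
where the transpose refers to the bilinear pairing. When $a,b$ lie over $\omega$, we use the same cutoffs on $N'$.

\subsection{Disjoint rays}

\begin{lem}\label{lem:upper}
Assume \eqref{eq:res}. If two $c$-rays with initial vectors $a$ and $b$ have images at distance at least $C_0h^{2/5}$, where $C_0$ is large enough, then $\|E_g(a,b)\|\le Ch^{1.12k}$.
\end{lem}

\begin{proof}
Let $\|f_1\|,\|f_2\|\le1$, and put $u_1=G_2\Pi_af_1$, $u_2=G_2\Pi_bf_2$. With $V_1=A_{g_2}-A_{g_1}$, \eqref{eq:moll} gives
\[
G_2=\sum_{m=0}^3(-G_1V_1)^mG_1+\mathcal O_{L^2\to H^2_h}(h^{1.6k-20n}).
\]
By Lemma \ref{lem:tube}, up to this remainder, $u_1$ and $u_2$ are concentrated on the lifts of their respective rays. Let $V_2=A_g-A_{g_2}$. The resolvent identity and symmetry give
\[
(G_g\Pi_af_1,\Pi_bf_2)=(u_1,\Pi_bf_2)-(V_2u_1,u_2)+(G_gV_2u_1,V_2u_2).
\]
The rays are separated and $V_2$ is local, so the first two terms are $\mathcal O(h^{1.6k-24n})$. The last term is $\mathcal O(h^{1.16k-12n})$. It remains to use $k\ge300n$.
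\end{proof}

\subsection{Intersecting rays}
A \emph{$c$-crossing} is a pair of $c$-rays $\gamma_1,\gamma_2$ with $\gamma_1(s_1)=\gamma_2(s_2)=x\in M$ such that, for $i=1,2$:
\begin{itemize}
\item $\gamma_i([0,s_i])$ is at distance at least $c$ from $\supp w$;
\item $\dist(\gamma_i(s),x)\ge c|s-s_i|$ along the whole ray.
\end{itemize}
Write $DE[\psi]=\p_t|_{t=0}E_{e^{2t\psi}g}(a,b)$, extended complex linearly in $\psi$.

\begin{lem}\label{lem:lower}
Assume \eqref{eq:res}, and let $a,b$ be the initial vectors of a $c$-crossing. Then $\|DE[\psi_j]\|\ge h^{2n}$ for some $j$ with $\mu_j\le h^{-1.01}$.
\end{lem}

\begin{proof}
By a quadratic change of variables, choose coordinates $y$ centered at $x$ in which $g$ is Euclidean up to $\mathcal O(|y|^2)$. Let $\xi_i=\dot\gamma_i(s_i)$. Fix $0\le\beta\in C_0^\infty(\{|z|<1\})$ with $\beta(0)>0$, and set
\[
\phi_i(s,y)=h^{-n/4}\beta\Big(\frac{y-s\xi_i}{\sqrt h}\Big)e^{i(y\cdot\xi_i-s/2)/h}.
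\]
In the Euclidean metric, $(\frac hi\p_s-\frac12h^2\Delta)\phi_i=\mathcal O(h)$. For $|s|\le Ch^{2/5}$ we have $|y|^2\le Ch^{4/5}$ on the support. The corresponding error for $g_1$ is therefore $\mathcal O(h^{4/5})$ in $H^1_h$, and Duhamel's formula gives
\begin{equation}\label{eq:packet}
U^0(s)\phi_i(0)=\phi_i(s)+\mathcal O_{H^1_h}(h^{1/5}),\qquad|s|\le Ch^{2/5}.
\end{equation}

Put $f_i=\rho_{g_1}U^0(-s_i)\phi_i(0)$, so that $\|f_i\|\le C$. Up to $\mathcal O(h^\infty)$, the function $\phi_i(0)$ is microlocalized within any fixed small multiple of $h^{2/5}$ from $(x,\xi_i)$. By Lemma \ref{lem:egorov}, $\Pi_af_1=f_1+\mathcal O(h^\infty)$ and $\Pi_bf_2=f_2+\mathcal O(h^\infty)$. Thus $u_1=G_g\Pi_af_1$ and $u_2=G_g\Pi_bf_2$ satisfy
\[
u_i=G_1f_i+\mathcal O_{H^2_h}(h^{2k/5-8n}).
\]

We compute $G_1f_i$ on the ball $\{|y|\le\sqrt h\}$ using \eqref{eq:G1}. By the second condition on a crossing, only the times $|s-s_i|\le Ch^{2/5}$ contribute. By the first condition and Duhamel's formula, $U(s)$ may be replaced by $U^0(s)$ for these times. Now \eqref{eq:packet} shows that, on this ball,
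\[
u_i=ie^{is_i/2h}h^{-1/2}\Big(h^{-n/4}B_i(y/\sqrt h)e^{iy\cdot\xi_i/h}+\mathcal O_{H^1_h}(h^{1/10})\Big),
\]
where $B_i(z)=\int_\R\beta(z-\tau\xi_i)\,d\tau\ge0$.

Take $\psi=\beta(y/\sqrt h)e^{-iy\cdot(\xi_1+\xi_2)/h}$. Differentiating the bilinear form of $A_{e^{2t\psi}g}$, we obtain
\begin{align*}
(DE[\psi]f_1,f_2)&=-\frac12\int\psi\big((n-2)h^2\langle du_1,du_2\rangle_g-nu_1u_2\big)\,dV_g\\
&=-\frac{e^{i(s_1+s_2)/2h}}{2h}\Big(\big(n+(n-2)\xi_1\cdot\xi_2\big)\int\beta B_1B_2\,dz+o(1)\Big).
\end{align*}
Since $n+(n-2)\xi_1\cdot\xi_2\ge2$, it follows that $\|DE[\psi]\|\ge1$.

Finally, expand $\psi$ in the basis $(\psi_j)$. As $\|\psi\|_{H^m}\le C_mh^{-m}$ for all $m$, the terms with $\mu_j>h^{-1.01}$ add up to $\mathcal O(h^\infty)$ in $C^1$. By \eqref{eq:res} their contribution to $DE[\psi]$ is negligible. There remain $\mathcal O(h^{-1.01n})$ terms with bounded coefficients, and the lemma follows.
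\end{proof}

\subsection{Random metrics}
From now on $g$ is given by \eqref{eq:random}.

\begin{prop}\label{prop:inc}
Almost surely, for each $l$ there is a set $J$ of finite measure with the following property. Given a comparison family $\mathcal B$ and $c>0$, there are $C,\lambda_0>0$ such that whenever $g'\in\mathcal B$ and $\lambda\ge\lambda_0$, $\lambda\notin J\cup J_{g'}$, satisfy (A) and \eqref{eq:data}, the following holds. If $a,b$ are the initial vectors of a $c$-crossing for $g$, then any two $c$-rays for $g'$ with initial vectors $a,b$ come within distance $Ch^{2/5}$ of each other.
\end{prop}

\begin{proof}
Fix $h$, two cutoffs $\Pi_a,\Pi_b$, and $j$ with $\mu_j\le h^{-1.01}$. Consider the event that \eqref{eq:res} holds and
\begin{equation}\label{eq:event}
\|E_g(a,b)\|\le h^{1.1k},\qquad\|\p_{X_j}E_g(a,b)\|\ge c_jh^{2n}.
\end{equation}
Freeze the other random variables, and write $E(X)$ for the dependence on $X=X_j$.

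Suppose that $X$ belongs to the event and $|Y-X|\le h^{15n}$. By a Neumann series the resolvent at $Y$ has norm at most $2h^{-4n}$. Hence
\[
\|E''(Y)\|\le Ch^{-12n}\|c_j\psi_j\|_{C^1}^2\le Ch^{-12n}c_j.
\]
Taylor's formula gives $\|E(Y)-E(X)\|\ge\frac12c_jh^{2n}|Y-X|$. The event therefore meets each interval of length $h^{15n}$ in a set of diameter at most $4h^{1.1k-2n}/c_j$. Its probability is at most $Ch^{1.1k-17n}/c_j$.

We have $c_j\ge C^{-1}h^{1.01(k+2n+1)}$, and there are $\mathcal O(h^{-4n})$ choices of $(\Pi_a,\Pi_b,j)$. So the union of these events has probability at most
\[
Ch^{0.09k-23.02n-1.01}\le Ch^2.
\]
By Fubini's theorem, almost surely the set of $\lambda$ for which one of them occurs has finite measure. Let $J$ be the union of this set and $J_g$.

Let $\lambda\notin J$ be large. By Lemmas \ref{lem:res} and \ref{lem:lower}, the second inequality in \eqref{eq:event} holds for some $j$. Therefore $\|E_g(a,b)\|>h^{1.1k}$. By \eqref{eq:green} and \eqref{eq:data}, $\|E_{g'}(a,b)\|\ge\frac12h^{1.1k}$. The conclusion follows from Lemma \ref{lem:upper}, applied to $g'$.
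\end{proof}

\section{Geodesics of a random metric}\label{sec4}

The argument of this section is a transversality argument in the spirit of \cite{KT}. Write $\gamma_v$ for the geodesic of $(N,g)$ with $\dot\gamma_v(0)=v$.

\begin{lem}\label{lem:generic}
Almost surely the following hold.
\begin{itemize}
\item[(a)] For every $x\in N$ there is a dense set $D_x\subset S_xN$ such that, for non-parallel $v_1,v_2\in D_x$, the equation $\gamma_{v_1}(t_1)=\gamma_{v_2}(t_2)$ forces $t_1=t_2=0$.
\item[(b)] For a dense set of $v\in SN$, no non-tangential geodesic of $M$ passing through $v$ has two points that are conjugate with multiplicity $n-1$.
\end{itemize}
\end{lem}

\begin{proof}
We use the following principle. Let $H(\sigma,z)\in\R^D$ be a $C^1$ function of $\sigma\in C^5(N)$ and of $z$ in a manifold of dimension $d<D$. Then almost surely $H(\sigma,\cdot)$ has no zero at which the full differential of $H$ is surjective.

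Indeed, the $\psi_j$ span a dense subspace of $C^5(N)$. So near such a zero, $H$ is a submersion in $z$ and finitely many of the $X_j$, say $m$ of them. With the other $X_j$ fixed, its zero set has dimension $m+d-D<m$, and projects to a null set in $\R^m$. Fubini's theorem and a countable covering prove the principle.

To check surjectivity, suppose we are given finitely many geodesic segments which overlap neither each other nor themselves along an arc. They have finitely many crossings. On each of them we can therefore choose a short arc avoiding all crossings, and vary $\sigma$ near this arc alone. If the variation vanishes on the arc, its normal gradient acts as an arbitrary source in the Jacobi equation. Since conjugate points are isolated, this moves the endpoint of the segment in any normal direction. Varying the length moves it tangentially.

(a) Fix a finite atlas, and call a direction in a chart rational if it is spanned by a vector with rational components. Suppose that two geometrically distinct geodesic loops at $x$, each stopped at its first return, have rational initial directions. This imposes $2n$ equations on the $n+2$ unknowns given by $x$ and the two lengths. The loops do not overlap, so almost surely this occurs for no $x$. Hence, for every $x$, all but at most two rational lines generate geodesics that never return to $x$.

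Among these remaining lines, suppose there are $n+1$ disjoint pairs whose geodesics meet again. This imposes $n(n+1)$ equations on $n+2(n+1)$ unknowns, and $n(n+1)>3n+2$ for $n\ge3$. The segments do not overlap, because none of the geodesics returns to $x$. So almost surely this occurs for no $x$. Removing a maximal family of disjoint pairs that meet again, we obtain $D_x$.

(b) Fix a point and a direction from a countable dense set. Conjugacy of $\gamma_v(t_1)$ and $\gamma_v(t_2)$ with multiplicity $n-1$ means that two Lagrangian spaces of normal Jacobi fields coincide. This imposes $n(n-1)/2\ge3$ equations on $(t_1,t_2)$.

Take a variation of $\sigma$ that vanishes to first order along the segment, with prescribed normal Hessian $B(t)$ on a short arc between $t_1$ and $t_2$. It changes the curvature operator by $-B$. It therefore displaces one Lagrangian relative to the other by the quadratic form $Y\mapsto\pm\int\langle BY,Y\rangle\,dt$. If the arc contains no point conjugate to $\gamma_v(t_1)$, every quadratic form arises in this way. The principle applies.
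\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec5}

Fix $g$ satisfying (V) and the conclusions of Proposition \ref{prop:inc} and Lemma \ref{lem:generic}. By compactness, there is a finite union $\mathcal V\subset SM$ of small neighborhoods of vectors tangent to non-tangential geodesics, which projects onto $M$. We may assume that it contains an inward vector at each boundary point.

Choose $l$ large and $c$ small. Each $v\in\mathcal V$ then lies on a $c$-ray that begins just before its geodesic enters $M$ and ends just after it leaves. We denote this ray by $\gamma_v$, parametrized so that $\dot\gamma_v(0)=v$. Let $\gamma'_v$ be the $g'$-geodesic, on the same parameter interval, that coincides with $\gamma_v$ near its starting point.

A pair of vectors of $\mathcal V$ with the same base point is called \emph{simple} if their rays meet only at the parameter values $(0,0)$. This is an open condition, and it holds for non-parallel vectors in $D_x\cap\mathcal V$. A compact set of simple pairs consists of $c$-crossings for some $c>0$.

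\begin{prop}\label{prop:local}
Let $\mathcal B'$ be a set of metrics on $N$, bounded in $C^{k-1}$, that are equal to $g$ outside a fixed compact subset of $M^{\rm int}$. There are a compact set $K$ of simple pairs and $\varepsilon,C>0$ with the following property. Suppose that $g'\in\mathcal B'$, $\|g'-g\|_{C^0}\le\varepsilon$, $0<\delta\le\varepsilon$, and
\begin{equation}\label{eq:inc}
\dist(\gamma'_{v_1},\gamma'_{v_2})\le\delta\quad\text{for all }(v_1,v_2)\in K.
\end{equation}
Then $\|F^*g'-g\|_{C^2}\le C\delta^{9/10}$ for a diffeomorphism $F$ of $M$ that is equal to the identity near $\p M$.
\end{prop}

\begin{proof}
We make finitely many choices that depend only on $g$ and $\mathcal B'$. The set $K$ collects the pairs used, and $\varepsilon$ is chosen last. By interpolation, $g'$ is close to $g$ in $C^{k-2}$. All maps below are bounded in $C^{k-5}$. Thus a $C^0$ bound $\mathcal O(\delta^\theta)$ implies a $C^3$ bound $\mathcal O(\delta^{0.99\theta})$.

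\emph{Step 1. Three geodesics.} Let $v_1,v_2,v_3\in\mathcal V$ be linearly independent and pairwise simple at $x_0$. Consider triples close to this one and based at a common point. We claim that the three $g'$-rays pass within $C\delta$ of one point, which is close to $x_0$.

Write $\gamma'_i$ for the rays. By \eqref{eq:inc} there are parameters $r_{ij}$ such that $\gamma'_i(r_{ij})-\gamma'_j(r_{ji})=\mathcal O(\delta)$ in local coordinates. The pairs are simple, so the $r_{ij}$ are as small as we wish once the neighborhood and $\varepsilon$ are small. Adding around the triangle, with indices modulo $3$, we get
\[
\sum_{i=1}^3(r_{i,i+1}-r_{i,i-1})(v_i+o(1))=\mathcal O(\delta).
\]
Linear independence gives $r_{i,i+1}-r_{i,i-1}=\mathcal O(\delta)$, which proves the claim.

\emph{Step 2. Local maps.} Let $x_0\in M^{\rm int}$, and take such a triple from $D_{x_0}$. Extend $v_1,v_2$ to unit vector fields on a small ball $O$ around $x_0$. For $x\in O$, minimize $|\gamma'_{v_1(x)}(r_1)-\gamma'_{v_2(x)}(r_2)|^2$ near $r_1=r_2=0$. The minimum is non-degenerate, and we define $F_O(x)=\gamma'_{v_1(x)}(r_1)$ there. By the implicit function theorem, $F_O$ is bounded in $C^{k-3}$ and is $C^1$ close to the identity.

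Let $\mathcal V_O$ be a small neighborhood of $v_3$ lying over $O$. For $v\in\mathcal V_O$ based at $x$, let $r(v)$ be the small parameter at which $\gamma'_v$ is nearest to $F_O(x)$. Step 1 gives
\begin{equation}\label{eq:focus}
\gamma'_v(r(v))=F_O(x)+\mathcal O(\delta).
\end{equation}
Near a point of $\p M$ we instead take $\mathcal V_O$ to be a small neighborhood of an inward vector. Then $\gamma'_v=\gamma_v$ up to parameter $0$, and \eqref{eq:focus} holds with $F_O$ the identity and $r=0$.

\emph{Step 3. The local maps are almost isometries.} Differentiate \eqref{eq:focus} in $v$, keeping $x$ fixed. This gives
\[
Y'(r)+\dot\gamma'_v(r)\,dr=\mathcal O(\delta^{0.99}),
\]
where $Y'$ is a Jacobi field along $\gamma'_v$. Near the starting point, $Y'$ equals the $g$-Jacobi field of the same variation, which is normal by the Gauss lemma. So $Y'$ is normal everywhere, and $dr=\mathcal O(\delta^{0.99})$ along the fibers. Consequently $r(v)=b(x)+\mathcal O(\delta^{0.98})$ in $C^1$, where $b(x)$ is the value of $r$ on a fixed section of $\mathcal V_O$.

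Next differentiate \eqref{eq:focus} along the geodesic flow of $g$. Since $\gamma'_{\Phi_tv}(r)=\gamma'_v(r+t)$, we get
\[
|dF_O(v)|_{g'}=|1+db(v)|+\mathcal O(\delta^{0.98}).
\]
With $q=F_O^*g'-g-db\otimes db$, this says that
\begin{equation}\label{eq:cap}
q(v,v)-2\,db(v)=\mathcal O(\delta^{0.98})
\end{equation}
on a spherical cap of fixed size. By analyticity and parity, the sum of a quadratic form and a linear form can vanish on a cap only if both vanish. These forms lie in a finite dimensional space, so $q$ and $db$ are $\mathcal O(\delta^{0.98})$. Hence $F_O^*g'=g+\mathcal O(\delta^{0.98})$.

\emph{Step 4. Gluing.} Cover $M$ by finitely many of the sets $O$, slightly shrunk. Let $x_0$ lie in the closures of two of them, $O_1$ and $O_2$. Choose $v_1,v_2\in D_{x_0}\cap\mathcal V_{O_1}$ and $v_3,v_4\in D_{x_0}\cap\mathcal V_{O_2}$, any three of which are linearly independent. Extend them to nearby points $x$.

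By \eqref{eq:focus}, $\gamma'_{v_3}$ and $\gamma'_{v_4}$ pass within $C\delta$ of $F_{O_2}(x)$. Since they have distinct directions, Step 1 shows that $\gamma'_{v_1}$ and $\gamma'_{v_2}$ do so too. The latter two also pass within $C\delta$ of $F_{O_1}(x)$, and they have distinct directions. Hence $F_{O_1}-F_{O_2}=\mathcal O(\delta)$ near $x_0$. By compactness this holds on all overlaps.

Embed $N$ in a Euclidean space, average the maps $F_O$ with a partition of unity, and project back to $N$. The resulting map $F$ is the identity near $\p M$ and is $C^1$ close to the identity. So it is a diffeomorphism of $M$. On each $O$ it differs from $F_O$ by $\mathcal O(\delta^{0.99})$ in $C^1$. Thus $F^*g'-g$ is $\mathcal O(\delta^{0.98})$ in $C^0$, and $\mathcal O(\delta^{9/10})$ in $C^2$.
\end{proof}

Under the assumptions of Theorem \ref{thm1}, with $\varepsilon$ small, the $\gamma'_v$ are $c$-rays for $g'$ for a fixed $c>0$. Proposition \ref{prop:inc} gives \eqref{eq:inc} with $\delta=Ch^{2/5}$. Since $\frac25\cdot\frac9{10}>\frac13$, Theorem \ref{thm1} follows.

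\section{Proof of Theorem \ref{thm2}}\label{sec6}

Assume also (V1). We enlarge $l$ if necessary, so that every geodesic leaving $M$ leaves $M_l$ shortly afterwards, without returning to $M$.

Suppose the theorem is false. Then there are $g'_m\in\mathcal B$ and $\lambda_m\to\infty$ that satisfy its hypotheses, and for which \eqref{eq:concl} with $C=m$ fails for every $F$. After passing to a subsequence, $g'_m\to g'$ in $C^{k-1}$. The main point is to prove that $g'$ is isometric to $g$.

Let $\mathcal G$ be the open set of strictly inward unit vectors at $\p M$ whose $g$-geodesics exit $M$. For $a\in\mathcal G$, write $\gamma_a$ and $\gamma'_a$ for the geodesics of $(M,g)$ and $(M',g')$ issued from $a$, and $L(a),L'(a)$ for their lengths.

Since $\Gamma$ is invariant under the flow, the strictly inward vectors that are not in $\mathcal G$ form a relatively closed set of $(2n-3)$-dimensional measure zero. Such a set cannot disconnect a manifold of dimension $2n-2$. So every component of $\mathcal G$ contains nearly tangential vectors. Their geodesics lie in $\mathcal C$, and we call them \emph{short}.

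Apply Proposition \ref{prop:inc} to $g'_m$ and to directions in $D_x$. Letting $m\to\infty$ and using the density of $D_x$, we obtain:
\begin{itemize}
\item[(I)] if $a,b\in\mathcal G$, if $L'(a),L'(b)<\infty$, and if $\gamma_a$ meets $\gamma_b$ in $M^{\rm int}$, then $\gamma'_a$ meets $\gamma'_b$, once both are extended to rays.
\end{itemize}

\subsection{Exit points and lengths}
Let $a\in\mathcal G$ and $L'(a)<\infty$. Let $x$ be an interior point of $\gamma_a$ very close to its exit point. An open set of directions at $x$ generates short geodesics. For $l$ large their rays lie in a normal ball around $x$ on which $g'=g$. By (I), the ray of $\gamma'_a$ meets all of them.

A curve avoiding $x$ meets only a null set of these rays, because $n\ge3$. Hence $\gamma'_a$ passes through $x$. It thus contains the final arc of $\gamma_a$. This arc cannot be the initial arc of $\gamma'_a$ reversed, since then $\gamma_a$ would retrace itself. So $\gamma_a$ and $\gamma'_a$ have the same exit vector.

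By the first variation formula, $L'-L$ is locally constant on the open set where $L'<\infty$. The set $\{a\in\mathcal G:L'(a)=L(a)\}$ is therefore open. It is closed in $\mathcal G$ by strict convexity, and it contains the short geodesics. Hence it equals $\mathcal G$.

The parts of the rays outside $M$ now agree for the two metrics. For non-parallel directions in $D_x$ these parts are disjoint. By density, the intersection in (I) can always be taken in $M'$.

\subsection{Jacobi curves}
For $a\in\mathcal G$, identify the normal Jacobi fields $Y$ along $\gamma_a$ with the normal Jacobi fields $Y'$ along $\gamma'_a$, through their initial data. They form a symplectic space of dimension $2n-2$. It contains the Lagrangian subspaces
\[
\ell_a(t)=\{Y:Y(t)=0\},\qquad\ell'_a(t)=\{Y:Y'(t)=0\},\qquad0\le t\le L(a).
\]
The two curves have the same endpoints, because the exit vectors agree on $\mathcal G$.

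The velocity of $\ell_a$ is the quadratic form $Y\mapsto|\dot Y(t)|^2$ on $\ell_a(t)$, which is positive definite, and similarly for $\ell'_a$. In particular, each curve meets a fixed Lagrangian subspace non-trivially for only finitely many $t$.

\begin{lem}\label{lem:incl}
The image of $\ell_a$ is contained in the image of $\ell'_a$.
\end{lem}

\begin{proof}
Let $0<t<L(a)$ and $0\ne Y\in\ell_a(t)$. Choose a variation $\gamma_{a(s)}$ by geodesics through $\gamma_a(t)$, with normal variation field $Y$. By (I), $\gamma'_{a(s)}(t_1(s))=\gamma'_a(t_2(s))$ for some $t_1(s),t_2(s)$. Along a sequence $s\to0$, these times converge to some $t_1,t_2$.

If $t_1=t_2$, then Fermi coordinates along $\gamma'_a$ show that $Y'(t_1)=0$. Otherwise $(t_1,t_2)$ is one of the finitely many self-crossings of $\gamma'_a$. The two tangents there are not parallel, and a Taylor expansion shows that $Y'(t_1)$ lies in their span, as in \cite[Lemma 5.3]{KMSSS}. Being normal, $Y'(t_1)$ lies in a fixed line.

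Thus $\ell_a(t)$ is a finite union of subspaces of two kinds. Those of the first kind are the non-zero intersections $\ell_a(t)\cap\ell'_a(t_1)$. Those of the second kind, one for each ordered self-crossing, consist of the $Y$ for which $Y'(t_1)$ lies in the given line. One of these subspaces must be all of $\ell_a(t)$.

If it is of the second kind, then $\ell_a(t)\cap\ell'_a(t_1)\ne0$, because $\dim\ell_a(t)\ge2$. Here $t_1$ belongs to a fixed finite set, so this happens for only finitely many $t$. For all other $t$ we have $\ell_a(t)=\ell'_a(t_1)$ for some $t_1$. The lemma follows by continuity.
\end{proof}

Lemma \ref{lem:incl} leaves open the possibility that $\ell'_a$ makes extra loops. We exclude them by comparing rotation numbers.

The initial data $(Y(0),\dot Y(0))$ give the symplectic space a compatible complex structure, depending smoothly on $a$. Let $\vartheta$ be the one-form on the Lagrangian Grassmannian that assigns to a quadratic form its trace. It is a constant multiple of the Maslov form $d\arg\det^2$, so it is closed and has discrete periods \cite{Arn}. It is positive on $\dot\ell_a$ and on $\dot\ell'_a$.

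The difference $\int_{\ell_a}\vartheta-\int_{\ell'_a}\vartheta$ is a period. It is continuous in $a$ and vanishes for short geodesics. Hence it vanishes on $\mathcal G$. We can therefore define a diffeomorphism $\tau_a$ of $[0,L(a)]$, regular in $a$, by
\[
\int_0^t\vartheta(\dot\ell_a)\,ds=\int_0^{\tau_a(t)}\vartheta(\dot\ell'_a)\,ds.
\]
We claim that
\begin{equation}\label{eq:jacobi}
\ell_a(t)=\ell'_a(\tau_a(t)).
\end{equation}

By continuity and Lemma \ref{lem:generic}(b), we may assume that $\ell_a$ is an embedded arc. Let $T_a$ be the closed set of times at which $\ell'_a$ lies on this arc. At almost every time in $T_a$, the vector $\dot\ell'_a$ is a positive multiple of the tangent to the arc. By Lemma \ref{lem:incl} and the area formula,
\[
\int_{\ell_a}\vartheta\le\int_{T_a}\vartheta(\dot\ell'_a)\,ds\le\int_{\ell'_a}\vartheta=\int_{\ell_a}\vartheta.
\]
The open complement of $T_a$ must then be empty. So $\ell'_a$ is an increasing reparametrization of $\ell_a$, which proves \eqref{eq:jacobi}.

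\subsection{Construction of the isometry}
For $v=\dot\gamma_a(t)\in SM^{\rm int}\setminus\Gamma$, put
\[
\Psi(v)=\gamma'_a(\tau_a(t)),\qquad r(v)=\tau_a(t)-t.
\]
The map $v\mapsto\dot\gamma'_a(\tau_a(t))$ into $SM'$ is injective. Differentiate $\Psi$ along a fiber $S_xM$, as in Step 3 above. By \eqref{eq:jacobi} the Jacobi field term vanishes, so that $d\Psi=\dot\gamma'_a\,dr$ along the fiber.

If $dr\ne0$ somewhere on the fiber, then $\Psi$ has rank one nearby. Its local image is a curve with unit tangent $\dot\gamma'_a$. Its level sets have dimension $n-2\ge1$, and $\dot\gamma'_a$ is constant on them. This contradicts injectivity. Hence $\Psi$ and $r$ are locally constant on $S_xM\setminus\Gamma$.

By (V1) and Eilenberg's inequality \cite[2.10.25]{Fed}, for almost every $x$ the set $\Gamma\cap S_xM$ has $(n-2)$-dimensional measure zero. Its complement in $S_xM$ is then connected. By continuity, $\Psi$ is constant on $S_xM\setminus\Gamma$ for every interior $x$, and this set is non-empty by (V). Thus $\Psi$ descends to a map $F_0$ on $M^{\rm int}$.

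Now \eqref{eq:focus} holds for $F_0$ with no error. So does \eqref{eq:cap}, and hence $F_0^*g'=g$. Points near $\p M$ lie on short geodesics, so $F_0$ is the identity there. Therefore $F_0:M\to M'$ is a covering map. Each boundary point has exactly one preimage, so $F_0$ is a diffeomorphism. The transformation law for the Christoffel symbols shows that $F_0\in C^k$.

Finally, the metrics $F_0^*g'_m$ are bounded in $C^{k-1}$, equal $g$ on a fixed collar, and converge uniformly to $g$. Proposition \ref{prop:inc}, applied to $g'_m$, shows that they satisfy \eqref{eq:inc} with $\delta=C\lambda_m^{-2/5}$ for large $m$. Proposition \ref{prop:local} now gives \eqref{eq:concl} for $g'_m$, with a constant independent of $m$. This contradiction proves Theorem \ref{thm2}.

\appendix

\section{A smooth metric for which stability fails}\label{app}

Translating a bump along a cylinder is a classical way to preserve geodesic data, see \cite{CK}. With suitably chosen ends it also preserves the boundary measurements, to all orders in $\lambda^{-1}$.

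Let $M=[0,6]\times\mathbb T^{n-1}$ and $g=dr^2+f(r)^2dy^2$. Here $f>0$ is smooth and $f=1$ on $[0,1]\cup[5,6]$. On $[2,4]$ we take $f=2+\chi$, where $0\le\chi\in C_0^\infty((2,4))$ and $\chi\ne0$. The lines $y=\text{const}$ show that (V) holds.

Let $g'$ be obtained by a small non-zero translation of $\chi$. The volumes of the sets $\{\dist(\cdot,\{r=0\})<s\}$ determine $f$. Hence $\inf_F\|F^*g'-g\|_{C^0}>0$, the infimum being over diffeomorphisms that fix the boundary.

\begin{prop}
We have $\|\Lambda_g^\lambda-\Lambda_{g'}^\lambda\|=\mathcal O(\lambda^{-\infty})$ for $\lambda$ outside a set of finite measure. Thus the conclusion of Theorem \ref{thm1} fails for $g$.
\end{prop}

\begin{proof}
Let $\lambda^2$ be at distance at least $\lambda^{-n}$ from both Dirichlet spectra. This excludes a set of finite measure. Let $u$ solve the Helmholtz equation for $g$, with boundary value of norm one in $H^{1/2}$. Then $\|u\|_{H^1}$ is polynomially bounded in $\lambda$. Write $u=\sum u_m(r)e^{im\cdot y}$.

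If $|m|>3\lambda/2$, then $u_m''=(|m|^2-\lambda^2)u_m$ where $f=1$. So $u_m$ and $u_m'$ are $\mathcal O(e^{-c|m|})\|u_m\|_{L^2}$ near $r=1/2$ and $r=11/2$. We cut $u_m$ off there, and keep only the two parts adjacent to the boundary.

If $|m|\le3\lambda/2$, then $\lambda^2-|m|^2/f^2\ge7\lambda^2/16$ on $[2,4]$. The WKB expansion is therefore valid there to all orders, uniformly in $m$. Its amplitudes are local expressions in $f$, and its phases are integrals of such expressions. So the transfer matrix across $[2,4]$ is unchanged, up to $\mathcal O(\lambda^{-\infty})$, when $\chi$ is translated. We replace $u_m$ on $[2,4]$ by the solution for $g'$ with the same Cauchy data at $r=2$, and join it to $u_m$ by a cutoff near $r=4$.

The resulting function $\tilde u$ equals $u$ near $\p M$ and satisfies $(-\Delta_{g'}-\lambda^2)\tilde u=\mathcal O_{L^2}(\lambda^{-\infty})$. Correcting it by the Dirichlet resolvent of $g'$, which is polynomially bounded, changes its normal derivative by $\mathcal O(\lambda^{-\infty})$.
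\end{proof}

\end{document}
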